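\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Conj}{Conjecture}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bpr}{\noindent\textbf{Proof}: }
\newcommand{\ep}{\hfill$\square$\medskip}

\title{Quasi-isometric embeddings of groups into Hilbert spaces:
volume growth and small distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cornulier, Tessera and Valette conjectured that a compactly generated,
locally compact group which embeds quasi-isometrically into a Hilbert
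space acts properly and cocompactly on a Euclidean space. They proved
this for amenable groups with Shalom's Property $H_{FD}$. We prove it,
with any superreflexive target, for all groups that are not of
intermediate growth. More precisely, an embedding forces the volume
growth to be at most $\exp(n^\alpha)$ for some $\alpha<1$, and for
groups of exponential growth we obtain the optimal bound on the
compression.

With no assumption on the growth, we prove the conjecture for
embeddings whose multiplicative distortion is below an absolute
constant greater than $1$. The general case remains open.

\medskip
\noindent{\sl Mathematics Subject Classification:} Primary 20F69;
Secondary 46B85, 22D10.\\
{\sl Key words and Phrases:} quasi-isometric embedding, volume growth,
compression, uniform convexity, 1-cocycle, Borsuk--Ulam theorem.
\end{abstract}

\noindent\textbf{Notation.} Throughout, $G$ is a compactly generated,
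locally compact group with left Haar measure $\mu$, and $S$ is a compact
symmetric generating subset containing $1$. The word length is
$|g|=|g|_S$, and $d_S(g,h)=|g^{-1}h|_S$. For functions of a positive
variable, $u\preceq v$ means that $u\le Cv$ at large arguments, for
some constant $C$. Banach spaces are real.

\section{Introduction}

Call $G$ \textit{Euclidean} if it has a proper, cocompact isometric
action on some $\R^d$. For a discrete group this means virtually
abelian. Euclidean groups are the only groups known to embed
quasi-isometrically into a Hilbert space.

\begin{Conj}[Cornulier, Tessera and Valette \cite{CTV}]\label{conj}
If $G$ embeds quasi-isometrically into a Hilbert space, then $G$ is
Euclidean.
\end{Conj}

The conjecture has been approached in three ways. The first is
cohomological: \cite[Theorem 1.4]{CTV} settles it for amenable groups
with Property $H_{FD}$, that is, those for which every unitary
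representation with nonzero reduced 1-cohomology contains a nonzero
finite-dimensional one. Erschler and Ozawa \cite{EO} later gave
probabilistic criteria for this property. The second is to find a
quasi-isometrically embedded 3-regular tree and apply Bourgain's theorem
\cite{Bo}. This works for non-amenable groups \cite{BS}, and for finitely
generated solvable or linear groups of exponential growth \cite{CT}. The
third uses random walks. It excludes finitely generated groups with
non-constant bounded harmonic functions \cite{LNP}, and those on which
the walk escapes faster than $\sqrt n$ \cite{NP}.

We show that volume growth alone is an obstruction.

\begin{Thm}[\textnormal{see \S\ref{s:qi}}]\label{i:growth}
If $G$ embeds quasi-isometrically into a superreflexive Banach space,
then $\log\mu(S^n)\preceq n^\alpha$ for some $\alpha<1$.
\end{Thm}

The case of polynomial growth follows from known results (Appendix
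\ref{app}), so we obtain the following alternative.

\begin{Cor}\label{i:alt}
Let $G$ have polynomial or exponential growth. Then
\begin{itemize}
\item either $G$ embeds quasi-isometrically into no superreflexive
Banach space,
\item or $G$ is Euclidean.
\end{itemize}
\end{Cor}

This applies to all the examples of groups with Property $H_{FD}$
listed in \cite{CTV}. It also proves Conjecture \ref{conj} for all
finitely generated elementary amenable groups, by Chou's theorem
\cite{Ch}, and for all finitely generated groups containing a free
subsemigroup of rank two, however distorted. To our knowledge both cases
are new.

For exponential growth there is a sharp quantitative statement. The
terminology is recalled in Section \ref{s:prel}.

\begin{Thm}[\textnormal{see \S\ref{s:exp}}]\label{i:comp}
Let $G$ have exponential growth, and let $E$ be a $q$-uniformly convex
Banach space.
\begin{itemize}
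\item[(1)] The compression $\rho$ of every uniform map $G\to E$ satisfies
$$\int_1^\infty\left(\frac{\rho(t)}{t}\right)^q\frac{dt}{t}<\infty.$$
\item[(2)] If $G$ is finitely generated, then for large $n$ every
embedding of $(S^n,d_S)$ into $E$ has bi-Lipschitz distortion at least
$c(\log n)^{1/q}$, where $c>0$ depends only on $E$.
\end{itemize}
\end{Thm}

Tessera \cite{Te} proved (1) for $L^p$ targets and groups containing a
quasi-isometrically embedded 3-regular tree. He also showed that it
cannot be improved: on a polycyclic group, every increasing function
satisfying the integral condition is dominated by the compression of a
1-cocycle in $L^q$. The bound (2) is attained by free groups in $L^q$
\cite{Bo,Ma}. Ryoo \cite{Ry} proved a bound of the same order for groups
of polynomial growth that are not virtually abelian.

These results rest on a counting argument. In a uniformly convex space,
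a Lipschitz path is nearly straight at most scales. This is the principle
behind Bourgain's theorem and the Markov convexity of Lee, Naor and Peres
\cite{LNP}. Our observation is that the first half of a nearly straight
path almost determines its endpoint, so that such paths are too few to
reach every point of an exponentially large ball. Related arguments show
that groups of exponential growth contain all finite binary trees with
bounded distortion (\S\ref{s:trees}), and that the finitely generated ones
have no 1-cocycle of linear growth in any reflexive space
(\S\ref{s:refl}).

\medskip

Our second main result makes no assumption on the group.

\begin{Thm}[\textnormal{see Section \ref{s:small}}]\label{i:small}
Put $\eps=10^{-12}$. The group $G$ is Euclidean if and only if, for some
choice of $S$, there are a map $f$ from $G$ to a Hilbert space and a
constant $A$ such that
\begin{equation}\label{e:small}
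(1-\eps)\,d_S(g,h)-A\;\le\;\|f(g)-f(h)\|\;\le\;d_S(g,h)+A
\qquad(g,h\in G).
\end{equation}
\end{Thm}

The point is that $\eps$ depends neither on $G$ and $S$ nor on $A$. We
have not tried to optimize it. The proof shows that an orbit of the
associated affine action is nearly convex and nearly symmetric at all
large scales. The Borsuk--Ulam theorem then prevents its dimension from
increasing with the scale.

\medskip

We do not prove Conjecture \ref{conj} in full. A counterexample would have
superpolynomial growth bounded by $\exp(n^\alpha)$ with $\alpha<1$, it
would satisfy \eqref{e:small} for no generating set, and by \cite{CTV} it
would not have Property $H_{FD}$. If finitely generated, it would also
have random walks with entropy $\preceq n^\beta$ for some $\beta<1/2$
(Corollary \ref{c:entropy}). We know of no group with this last property
other than the virtually nilpotent ones, but the available general lower
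bounds on entropy are much weaker; see \cite{Bl}.

\section{Preliminaries}\label{s:prel}

\subsection{Uniform maps and 1-cocycles}

For a map $f$ from a metric space to a Banach space, the
\textit{compression} and the \textit{dilation} are
$$\rho(t)=\inf_{d(x,y)\ge t}\|f(x)-f(y)\|,\qquad
\delta(t)=\sup_{d(x,y)\le t}\|f(x)-f(y)\|.$$
The map is \textit{uniform} if $\delta$ is finite. On $G$, or on a
connected graph, a uniform map is a \textit{quasi-isometric embedding} if
$\rho(t)\succeq t$.

Let $\pi$ be a continuous isometric representation of $G$ on a Banach
space. A \textit{1-cocycle} is a continuous map $b$ into this space with
$b(gh)=b(g)+\pi(g)b(h)$. It is the orbit map at $0$ of the affine
isometric action $g\cdot z=\pi(g)z+b(g)$, and
$\|b(g)-b(h)\|=\|b(g^{-1}h)\|$. It has \textit{linear growth} if it is a
quasi-isometric embedding. We will use the following averaging result,
which goes back to Gromov.

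\begin{Prop}[\textnormal{\cite[Proposition 4.4]{CTV}}]\label{p:average}
Suppose that $G$ is amenable and has a uniform map into a Hilbert space
with compression $\rho$ and dilation $\delta$. Then, for some constant
$a$, there is a 1-cocycle of $G$ in a Hilbert space with compression at
least $\rho-a$ and dilation at most $\delta+a$.
\end{Prop}

Recall also that groups of subexponential growth are amenable \cite{Gu}.

\subsection{Uniform convexity}

A Banach space $E$ is \textit{$q$-uniformly convex} with constant $K$,
where $2\le q<\infty$, if
\begin{equation}\label{e:uc}
\|x\|^q+K^{-q}\|y\|^q\le\tfrac12\big(\|x+y\|^q+\|x-y\|^q\big)
\qquad(x,y\in E).
\end{equation}
For Hilbert spaces $q=2$ and $K=1$. Every superreflexive space has an
equivalent norm of this kind, for some $q$ and $K$ \cite{Pi}. The next
lemma is a special case of Pisier's martingale inequality \cite{Pi}.

\begin{Lem}\label{l:dyadic}
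Let $E$ satisfy \eqref{e:uc}, let $R$ be a power of $2$, and let
$z_0,\dots,z_R\in E$ satisfy $\|z_{i+1}-z_i\|\le1$. For
$\ell=1,2,4,\dots,R/2$ and $0\le j<R/2\ell$, put
$$\Delta_{\ell,j}=z_{2j\ell}-2z_{(2j+1)\ell}+z_{(2j+2)\ell}.$$
Then
$$\sum_\ell\frac{2\ell}{R}\sum_j
\left(\frac{\|\Delta_{\ell,j}\|}{2\ell}\right)^q\le K^q.$$
\end{Lem}

\bpr Let $a_\ell$ be the mean of $\|z_{(i+1)\ell}-z_{i\ell}\|^q/\ell^q$
over $0\le i<R/\ell$. Apply \eqref{e:uc} to
$x=(z_{(2j+2)\ell}-z_{2j\ell})/2\ell$ and $y=\Delta_{\ell,j}/2\ell$, and
average over $j$. This bounds the term of index $\ell$ by
$K^q(a_\ell-a_{2\ell})$. The sum telescopes, and $a_1\le1$.\ep

\subsection{From groups to graphs}

For a connected graph $\Gamma$ of bounded degree, put
$$v(r)=\log\max_{x\in\Gamma}|B(x,r)|,$$
where balls are closed. This function is nondecreasing, and subadditive on
the integers. In particular the limit
$$\omega(\Gamma)=\lim_{n\to\infty}v(n)/n=\inf_{n\ge 1}v(n)/n$$
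exists. The following discretization is standard.

\begin{Lem}\label{l:net}
Suppose that $S$ is a neighbourhood of $1$. There is a connected graph
$\Gamma$ of bounded degree, with vertex set contained in $G$, such that
$d_\Gamma\le d_S\le5d_\Gamma$ on $\Gamma$ and
$\mu(S^n)\le\mu(S^2)e^{v(n+2)}$ for all $n$.
\end{Lem}

\bpr As vertex set take a maximal set $Y\ni1$ for which the sets $yS$,
$y\in Y$, are pairwise disjoint. Then $G=YS^2$. Join two vertices when
their $d_S$-distance is at most $5$. The degrees are at most
$\mu(S^6)/\mu(S)$, and $d_S\le5d_\Gamma$. Moving each interior point of a
$d_S$-geodesic between two vertices to a vertex within distance $2$ shows
that $d_\Gamma\le d_S$. Finally, $S^n$ is covered by the sets $yS^2$ with
$y\in Y\cap S^{n+2}$.\ep

Some power of $S$ is always a neighbourhood of $1$. Since Theorems
\ref{i:growth} and \ref{i:comp}(1) do not depend on $S$, we may use this
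lemma in their proofs.

\section{Embeddings and volume growth}

In \S\S\ref{s:count}--\ref{s:trees}, $\Gamma$ is a connected graph of
bounded degree and $E$ is a Banach space satisfying \eqref{e:uc}.

\subsection{Counting straight paths}\label{s:count}

\begin{Prop}\label{p:count}
Let $R$ be a power of $2$, put $\omega=v(R)/R$, and let $B=B(o,R)$ be a
ball with $e^{\omega R}$ vertices. Let $\mathcal T$ be the set of those
$t\in\{1,2,4,\dots\}$ for which
$$t\le R/32,\qquad\omega t\ge2,\qquad v(t)\le\tfrac98\,\omega t.$$
Then the compression $\rho$ of any $1$-Lipschitz map
$f:(B,d_\Gamma)\to E$ satisfies
$$\sum_{t\in\mathcal T}\left(\frac{\rho(t)}{t}\right)^q\le4(64K)^q.$$
\end{Prop}

\bpr For each $z\in B$ fix a path $o=x_0,x_1,\dots,x_R=z$ which follows a
geodesic to $z$ and then stays there. Let $\Delta_{\ell,j}(z)$ be the
second differences of the sequence $(f(x_i))$, as in Lemma
\ref{l:dyadic}.

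Fix $t\in\mathcal T$, and put $\ell=16t$ and $m=R/2\ell=R/32t$. Let
$$J(z)=\{0\le j<m:\ \|\Delta_{\ell,j}(z)\|<\rho(t)/2\},$$
and call $z$ \textit{straight} if $|J(z)|\ge m/2$. We claim that at most
half of the vertices of $B$ are straight.

Fix a set $J$ with $|J|\ge m/2$. We count the vertices $z$ with $J(z)=J$
by choosing $x_\ell,x_{2\ell},\dots,x_{2m\ell}=z$ in turn. At each of
these $2m$ steps there are at most $e^{v(\ell)}\le e^{16v(t)}$
possibilities. If $j\in J$, then $f(x_{(2j+2)\ell})$ is at distance less
than $\rho(t)/2$ from the vector $2f(x_{(2j+1)\ell})-f(x_{2j\ell})$, which
is already known. Any two candidates for $x_{(2j+2)\ell}$ therefore have
images less than $\rho(t)$ apart, and so are less than $t$ apart. This
step thus has at most $e^{v(t)}$ possibilities. Hence the number of $z$
with $J(z)=J$ is at most
$$\exp\big((32m-15|J|)\,v(t)\big)\le\exp\big(\tfrac{49}{2}\,m\,v(t)\big)
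\le\exp\big(\tfrac{441}{512}\,\omega R\big).$$
There are at most $2^m$ sets $J$, and $m\le\omega R/64$. So there are at
most $e^{0.9\,\omega R}$ straight vertices. Since $\omega R\ge64$, the
claim follows.

If $z$ is not straight, then
$$\frac1m\sum_j\left(\frac{\|\Delta_{\ell,j}(z)\|}{2\ell}\right)^q
\ge\frac12\left(\frac{\rho(t)}{64t}\right)^q.$$
The mean of the left-hand side over all $z\in B$ is therefore at least
$\frac14(\rho(t)/64t)^q$. The paths do not depend on $t$, so by Lemma
\ref{l:dyadic} the sum of these means over $t\in\mathcal T$ is at most
$K^q$.\ep

\subsection{Groups with exponential growth}\label{s:exp}

Suppose that $\omega(\Gamma)>0$. Choose $t_0\ge2/\omega(\Gamma)$ such that
$v(t)\le\frac98\omega(\Gamma)t$ for $t\ge t_0$. For every $R$ we have
$v(R)/R\ge\omega(\Gamma)$. Hence the set $\mathcal T$ of Proposition
\ref{p:count} contains all powers of $2$ in $[t_0,R/32]$.

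\medskip
\noindent\textbf{Proof of Theorem \ref{i:comp}.} (1) The graph $\Gamma$ of
Lemma \ref{l:net} has $\omega(\Gamma)>0$. The restriction of a uniform map
to $\Gamma$ is Lipschitz, and after scaling we may assume that it is
$1$-Lipschitz. Its compression is at least $\rho$, because
$d_\Gamma\le d_S$. Letting $R\to\infty$ in Proposition \ref{p:count} gives
$\sum_k(\rho(2^k)/2^k)^q<\infty$. As $\rho$ is nondecreasing, the integral
converges.

(2) Let $\Gamma$ be the Cayley graph, and $R$ the largest power of $2$ not
exceeding $n$. An embedding of $S^n$ with distortion $D$ can be scaled to
be $1$-Lipschitz with $\rho(t)\ge t/D$. Proposition \ref{p:count} then
gives
$$4(64KD)^q\ge|\mathcal T|\ge\log_2n-O(1).$$
The right-hand side exceeds $\frac12\log_2 n$ for large $n$.\ep

\subsection{Quasi-isometric embeddings}\label{s:qi}

\begin{Thm}\label{t:graph}
Let $\Gamma$ be infinite, and let $f:\Gamma\to E$ be $1$-Lipschitz with
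$\rho(t)\ge t/D$ for large $t$. Put $M=\lfloor4(64KD)^q\rfloor+5$. Then
$$v(r)\preceq r^\alpha,\qquad\text{where }\
\alpha=1-\frac{\log_2(9/8)}{M}.$$
\end{Thm}

\bpr By subadditivity, the sequence $\omega_k=v(2^k)/2^k$ is
nonincreasing. Let $k$ be so large that $v(2^k)\ge3$ and $\rho(t)\ge t/D$
for $t\ge2^k$. Suppose that $\omega_k\le\frac98\omega_{k+M}$, and apply
Proposition \ref{p:count} with $R=2^{k+M}$ and $\omega=\omega_{k+M}$. For
$t=2^k,\dots,2^{k+M-5}$ we have
$$v(t)\le\omega_kt\le\tfrac98\,\omega t\qquad\text{and}\qquad
\omega t\ge\tfrac89\,v(2^k)\ge2.$$
So these $M-4$ numbers lie in $\mathcal T$, and $M-4\le4(64KD)^q$. This
contradicts the choice of $M$.

Thus $\omega_{k+M}<\frac89\omega_k$ for all large $k$. It follows that
$\omega_k\preceq(8/9)^{k/M}$, that is, $v(2^k)\preceq2^{\alpha k}$. We
conclude by monotonicity of $v$.\ep

\noindent\textbf{Proof of Theorem \ref{i:growth} and Corollary
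\ref{i:alt}.} We may assume that $G$ is not compact. Renorm the target so
that \eqref{e:uc} holds, restrict the embedding to the graph of Lemma
\ref{l:net}, and scale it to be $1$-Lipschitz. Theorem \ref{t:graph} then
gives Theorem \ref{i:growth}. In particular, a group of exponential growth
has no such embedding. Groups of polynomial growth are covered by
Proposition \ref{p:poly}.\ep

\begin{Rem}
For graphs, no exponent $\alpha<1$ works for all $D$. Fix an integer
$p\ge3$. Consider the rooted tree in which a vertex of depth $i$ has one
child if the base $p$ expansion of $i$ contains the digit $p-1$, and two
children otherwise. It has $2^{(p-1)^k}$ vertices of depth $p^k$, so
$v(r)\succeq r^{\log(p-1)/\log p}$. Every descending path of length $L$
contains an unbranched subpath of length at least $L/2p^2$. Following
\cite[\S2.1]{LNP}, assign orthonormal vectors to the maximal unbranched
paths, label each edge by the vector of its path, and map each vertex to
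the sum of the labels between it and the root. This is a bi-Lipschitz
embedding into a Hilbert space. An exponent independent of $D$ would
therefore require some use of the group structure.
\end{Rem}

\begin{Cor}\label{c:entropy}
Let $G$ be a finitely generated group which embeds quasi-isometrically
into a Hilbert space. There is $\beta<1/2$ such that, for every finitely
supported symmetric probability measure $\nu$ on $G$, the Shannon entropy
satisfies $H(\nu^{*n})\preceq n^\beta$.
\end{Cor}

\bpr Let $\alpha\in(0,1)$ be as in Theorem \ref{i:growth}. The group is
amenable, so Proposition \ref{p:average} provides a 1-cocycle $b$ of
linear growth. Let $W_n$ be the random walk. We recall why it is
diffusive (cf.\ \cite{NP}). With $P=\pi(\nu)$ and $\xi=\EE\,b(W_1)$, the
cocycle relation and the symmetry of $\nu$ give
$$\EE\|b(W_{n+1})\|^2=\EE\|b(W_n)\|^2+\EE\|b(W_1)\|^2
-2\big\langle(1+P+\dots+P^{n-1})\xi,\xi\big\rangle.$$
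The inner product is nonnegative, as $P$ is a self-adjoint contraction.
Hence $\EE|W_n|\preceq\sqrt n$. Conditioning on $|W_n|$ and using Jensen's
inequality, we get
$$H(W_n)\le H(|W_n|)+\EE\log\big|S^{|W_n|}\big|
\preceq\log n+n^{\alpha/2}.$$
So $\beta=\alpha/2$ works.\ep

\subsection{Finite trees}\label{s:trees}

We do not know whether every group of exponential growth contains a
quasi-isometrically embedded 3-regular tree. The finite analogue is true.

\begin{Prop}
Suppose that $\omega=\omega(\Gamma)>0$. Let $T_N$ be the binary tree of
depth $N$, and let $0<\eta<1$. For every large integer $\ell$ there is a
map $\varphi:T_N\to\Gamma$ with
$$\tfrac{1-\eta}{2}\,\ell\,d(a,a')\le d(\varphi(a),\varphi(a'))
\le\ell\,d(a,a')\qquad(a,a'\in T_N).$$
\end{Prop}

\bpr Choose a ball $B(o,N\ell)$ with at least $e^{\omega N\ell}$ vertices,
and a spanning tree of shortest paths from $o$. For $z$ in the ball, let
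$z_i$ be the vertex at distance $\min(i\ell,d(o,z))$ from $o$ on the tree
path to $z$. The sequences $(z_0,\dots,z_i)$ with $i\le N$, ordered by
extension, are the nodes of a rooted tree. It has at least
$e^{\omega N\ell}$ nodes of depth $N$, each node has at most $e^{v(\ell)}$
children, and a node of given depth is determined by its last term.

Put $\lambda=e^{(1-\eta/2)\omega\ell}$. As long as some node of depth less
than $N$ has fewer than $\lambda$ remaining children, delete it together
with its descendants. In all, this removes at most
$N\lambda e^{(N-1)v(\ell)}$ nodes of depth $N$. For large $\ell$ this is
less than $e^{\omega N\ell}$, so the root survives.

Map $T_N$ at random into the remaining tree, sending root to root, and
each child of a vertex $a$ independently to a uniformly chosen child of
the image of $a$. Let $\varphi(a)$ be the last term of the image of $a$.
The upper bound holds by construction. Let $a\ne a'$ have last common
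ancestor $c$, with $k=d(a,c)\ge d(a',c)$, so that $k\ge d(a,a')/2$. Given
$\varphi(c)$ and $\varphi(a')$, the vertex $\varphi(a)$ takes each value
with probability at most $\lambda^{-k}$. Hence
$d(\varphi(a),\varphi(a'))\le(1-\eta)k\ell$ has probability at most
$\lambda^{-k}e^{v((1-\eta)k\ell)}$, which tends to $0$ as
$\ell\to\infty$. A union bound over the pairs $(a,a')$ ends the proof.\ep

\subsection{Cocycles in reflexive spaces}\label{s:refl}

For equivariant maps, the mean ergodic theorem can replace uniform
convexity. (For results under a mixing assumption on the representation,
see \cite{Th}.)

\begin{Prop}
A finitely generated group of exponential growth has no 1-cocycle of
linear growth in a reflexive Banach space $E$.
\end{Prop}

\bpr Order $S$, and call a word \textit{normal} if it is lexicographically
least among the shortest words representing the same element. Subwords of
normal words are normal. Let $\Omega\subset S^{\Z}$ consist of the
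sequences $\sigma$ all of whose finite subwords are normal, with the shift
$(\tau\sigma)_i=\sigma_{i+1}$. By compactness, for each $k$, a subword of
length $k$ far enough from both ends of a normal word occurs in $\Omega$.
As the number of normal words grows exponentially, $\Omega$ has positive
topological entropy. Choose an invariant probability measure with entropy
$h>0$.

Let $b$ be a 1-cocycle, and put $g_n=\sigma_1\cdots\sigma_n$. The formula
$UF(\sigma)=\pi(\sigma_1)F(\tau\sigma)$ defines an invertible isometry of
the reflexive space $L^2(\Omega,E)$. Take $F(\sigma)=b(\sigma_1)$. By the
mean ergodic theorem, the averages
$$\frac1n\sum_{k=0}^{n-1}U^kF=\frac{b(g_n)}{n}\qquad\text{and}\qquad
\frac1n\sum_{k=1}^{n}U^{-k}F$$
converge to the same limit $\bar F$, namely the projection of $F$ to
$\ker(1-U)$ along the closure of the range of $1-U$. The second average
depends only on the past $(\sigma_i)_{i\le0}$, and hence so does $\bar F$.

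Suppose that $\|b(g)\|\ge c|g|-A$ with $c>0$, and let $\eta>0$. With
probability $1-o(1)$, the element $g_n$ lies in the set
$\{g:\|b(g)-n\bar F\|\le\eta n\}$. This set depends only on the past and
has diameter at most $(2\eta n+A)/c$. Since $g_n$ determines
$\sigma_1,\dots,\sigma_n$,
$$nh=H(g_n\mid\text{past})\le\log2+
\Big(\frac{2\eta n+A}{c}+o(n)\Big)\log|S|.$$
This is false for small $\eta$ and large $n$.\ep

\section{Embeddings with small distortion}\label{s:small}

This section proves Theorem \ref{i:small}. We put $\eps=10^{-12}$ and
$\theta=1/500$, so that $2\sqrt\eps=\theta^2/2$.

\subsection{Reduction to a cocycle}

Suppose first that $G$ acts properly and cocompactly by isometries on
$\R^d$, with every point within distance $c$ of the orbit of $0$. For
$R>2c$, put $S=\{g:\|g\cdot0\|\le R\}$. Cutting the segment $[0,g\cdot0]$
into pieces of length at most $R-2c$ shows that $S$ generates $G$, and
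$$\frac{\|g\cdot0\|}{R}\le|g|_S\le\frac{\|g\cdot0\|}{R-2c}+1.$$
So $f(g)=(g\cdot0)/R$ satisfies \eqref{e:small} when $R$ is large.

From now on assume \eqref{e:small}. By Proposition \ref{p:poly}, it is
enough to show that $G$ has polynomial growth.

By Theorem \ref{i:growth}, $G$ is amenable. Proposition \ref{p:average}
gives a 1-cocycle $b$ in a Hilbert space $\HH$ with
$(1-\eps)|g|-A'\le\|b(g)\|\le|g|+A'$ for some $A'$. Replace $S$ by $S^k$
and $b$ by $b/(k+A')$, with $k$ large. Then $S$ is a neighbourhood of $1$,
and for some $n_0\ge1$,
\begin{equation}\label{e:b}
\|b(g)\|\le|g|\ \text{ for all }g,\qquad
\|b(g)\|\ge(1-2\eps)|g|\ \text{ if }|g|\ge n_0.
\end{equation}

Let $X=b(G)$ and $X_r=\{x\in X:\|x\|\le r\}$. By \eqref{e:b}, each $X_r$
is compact. Write $d_X(z)$ for the distance from $z\in\HH$ to $X$. This
distance is attained, and $d_X$ is $1$-Lipschitz and invariant under the
affine action.

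Given $g$ with $n=|g|\ge n_0$, write $g=s_1\cdots s_n$ with $s_i\in S$,
and put
$$g_i=s_1\cdots s_i,\qquad\xi_i=b(g_i)-b(g_{i-1}),\qquad u=b(g)/n.$$
The vectors $\xi_i$ have norm at most $1$ and mean $u$. The mean of
$\|\xi_i-u\|^2$ is therefore at most $1-\|u\|^2\le4\eps$, and so
\begin{equation}\label{e:straight}
\sum_{i=1}^n\|\xi_i-u\|\le\theta^2n/2.
\end{equation}

\subsection{The orbit is nearly convex and nearly symmetric}

\begin{Lem}\label{l:mid}
For all $x,y\in X$ we have
$d_X\big(\frac{x+y}{2}\big)\le\theta^2\|x-y\|+n_0$.
\end{Lem}

\bpr By invariance we may take $x=0$ and $y=b(g)$. If $|g|<n_0$, then
$d_X(y/2)\le\|y\|\le n_0$. Otherwise let $i=\lfloor n/2\rfloor$. Then
$\|iu-y/2\|\le1$, and \eqref{e:straight} gives
$\|b(g_i)-iu\|\le\theta^2n/2\le\theta^2\|y\|$.\ep

The next lemma extends a geodesic backwards. It uses the fact that, up to
the action of $G$, the edges form a compact set.

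\begin{Lem}\label{l:sym}
There is $n_1$ such that $d_X(-x)\le5\theta\|x\|+n_1$ for all $x\in X$.
\end{Lem}

\bpr The sets
$$S_k=\{s\in S:\ d_X(j\,b(s))\le2\theta j\ \text{ for }j=1,\dots,k\}$$
are compact and decreasing. Let $S_\infty$ be their intersection, which
contains $1$. By compactness there is $k_0$ such that $b(S_{k_0})$ lies in
the open $\theta$-neighbourhood of $b(S_\infty)$. Consequently
\begin{equation}\label{e:ray}
d_X(j\,b(s))\le3\theta j\qquad\text{for all }s\in S_{k_0}
\text{ and all integers }j\ge1.
\end{equation}

Put $n_1=\max(n_0,2k_0/\theta)$, and let $x=b(g)$. If $|g|<n_1$, then
$d_X(-x)\le\|x\|\le n_1$. So assume that $n=|g|\ge n_1$. As in the rising
sun lemma, choose $i\in\{0,\dots,\lceil\theta n\rceil\}$ maximizing
$$F(i)=\theta i-\sum_{j=1}^i\|\xi_j-u\|.$$
By \eqref{e:straight},
$\theta i\ge F(i)\ge F(\lceil\theta n\rceil)\ge\theta^2n/2$. Hence
$k_0\le i\le2\theta n$. For $1\le j\le i$, the inequality $F(i)\ge F(i-j)$
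gives
\begin{equation}\label{e:sun}
\|b(g_i)-b(g_{i-j})-ju\|\le\theta j.
\end{equation}
In particular $\|\xi_i-u\|\le\theta$. So $b(g_i)-j\xi_i$ is within
$2\theta j$ of the point $b(g_{i-j})$ of $X$, for $1\le j\le i$.

Put $s=s_i^{-1}$. Then $\xi_i=-\pi(g_i)b(s)$, so that
$b(g_i)-j\xi_i=g_i\cdot(j\,b(s))$ for every $j$. By invariance of $d_X$,
we have just shown that $s\in S_i\subset S_{k_0}$. Now \eqref{e:ray} with
$j=n+i$ gives
$$d_X\big(b(g_i)-(n+i)\xi_i\big)\le3\theta(n+i).$$
The difference between this point and $-x=-nu$ is
$(b(g_i)-iu)-(n+i)(\xi_i-u)$. By \eqref{e:sun}, its norm is at most
$\theta(n+2i)$. Therefore
$d_X(-x)\le\theta(4n+5i)\le5\theta\|x\|$.\ep

Let $Q_r$ be the closed convex hull of $X_r\cup(-X_r)$. It is a compact,
convex, symmetric subset of the ball of radius $r$.

\begin{Lem}\label{l:hull}
For all large $r$, we have $d_X\le r/48$ on $Q_r$.
\end{Lem}

\bpr Take $r\ge\max(n_1/\theta,n_0/\theta^2)$. By Lemma \ref{l:sym},
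$d_X\le6\theta r$ on $X_r\cup(-X_r)$. Suppose that $z,z'\in Q_r$ are
within $ar$ of points $x,x'\in X$, where $a\le1/2$. Then
$\|x-x'\|\le3r$, and Lemma \ref{l:mid} gives
$d_X(\frac{z+z'}{2})\le(a+4\theta^2)r$. Applying this fourteen times, we
get $d_X\le(6\theta+56\theta^2)r$ at every average of $2^{14}$ points of
$X_r\cup(-X_r)$.

We finish with Maurey's sampling argument. A convex combination $z$ of
points of $X_r\cup(-X_r)$ is the expectation of a random point of this
set. The average of $2^{14}$ independent copies has mean square distance
at most $2^{-14}r^2$ from $z$. Hence
$$d_X(z)\le(2^{-7}+6\theta+56\theta^2)\,r<r/48,$$
and the bound passes to the closure.\ep

\subsection{Bounding the dimension at all scales}

Fix a multiple $r_0$ of $4$ such that $3r_0/4\ge n_0$ and Lemma
\ref{l:hull} holds for all $r\ge r_0$. Put
$$r_k=12^kr_0,\qquad C_k=r_k^{-1}Q_{r_k}.$$
The next lemma passes from one scale to the preceding one. It improves
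the lower bound on the norm, so errors do not accumulate when it is
iterated.

\begin{Lem}\label{l:down}
For every $k\ge1$ there is an odd, $12$-Lipschitz map
$$\Phi_k:\{z\in C_k:\|z\|\ge1/16\}\longrightarrow
\{z\in C_{k-1}:\|z\|\ge1/2\}.$$
\end{Lem}

\bpr Let $\Phi_k(z)$ be the point of $C_{k-1}$ nearest to
$\frac34z/\|z\|$. The nearest point projection onto a closed, convex,
symmetric set is odd and $1$-Lipschitz, and $z\mapsto z/\|z\|$ is
$16$-Lipschitz on $\{\|z\|\ge1/16\}$. So $\Phi_k$ is odd and
$12$-Lipschitz.

The point $y=r_kz/(16\|z\|)$ belongs to $Q_{r_k}$. By Lemma \ref{l:hull}
it is within $r_k/48$ of some $x\in X$, and then
$\|x\|\le r_k/16+r_k/48=r_{k-1}$. Dividing by $r_{k-1}$, we see that
$\frac34z/\|z\|$ is within $1/4$ of $C_{k-1}$. Thus
$\|\Phi_k(z)\|\ge1/2$.\ep

\begin{Def}
Let $\Sigma_m$ be the unit sphere of $\ell_1^m$, which is empty for $m=0$.
An \textit{$m$-frame at level $k$} is an odd Lipschitz map
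$\varphi:\Sigma_m\to C_k$ with $\|\varphi\|\ge1/2$ everywhere.
\end{Def}

We use the Borsuk--Ulam theorem in the same way as in the theorem of
Krein, Krasnosel'skii and Milman that nearby subspaces of a normed space
have equal dimension.

\begin{Lem}\label{l:BU}
There is $N$ such that no $(N+1)$-frame exists at any level.
\end{Lem}

\bpr The compact set $C_0$ lies in the $1/4$-neighbourhood of a subspace
$V$ of some finite dimension $N$. Given an $(N+1)$-frame at level $k$,
compose it with $\Phi_k,\dots,\Phi_1$ and then with the orthogonal
projection onto $V$. The result is a continuous odd map
$\Sigma_{N+1}\to V\smallsetminus\{0\}$. As $\Sigma_{N+1}$ is an
$N$-sphere, this contradicts the Borsuk--Ulam theorem.\ep

\begin{Lem}\label{l:cover}
There is $M$ with the following property. For every $k>N$ there is
$r\in\{r_{k-N},\dots,r_k\}$ such that $X_r$ is covered by $M$ balls of
radius $r/3$.
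\end{Lem}

\bpr Put $L_0=0$ and $L_{m+1}=12(2L_m+1)$. Starting with the empty frame,
we try to construct, for $m=0,1,\dots,N+1$, an $L_m$-Lipschitz $m$-frame
$\varphi_m$ at level $k-m$.

Suppose that $\varphi_m$ is given, with $m\le N$, and put $r=r_{k-m}$.
Extend $\varphi_m$ to $\ell_1^m$ by $\varphi_m(0)=0$ and
$\varphi_m(ta)=t\varphi_m(a)$ for $a\in\Sigma_m$ and $t\in\R$. The
extension is $(2L_m+1)$-Lipschitz and satisfies
$\|\varphi_m(a)\|\ge\|a\|_1/2$. Its image $Z$ is invariant under
multiplication by scalars.

Suppose that some $w\in r^{-1}X_r$ is at distance at least $1/4$ from $Z$.
For $(a,t)\in\Sigma_{m+1}$ put
$$\psi(a,t)=\varphi_m(a)+tw.$$
This map is odd and $(2L_m+1)$-Lipschitz, and takes values in $C_{k-m}$ by
convexity and symmetry. Moreover $\|\psi(a,t)\|\ge|t|/4$ and
$\|\psi(a,t)\|\ge\|a\|_1/2-|t|$, whence
$$1=\|a\|_1+|t|\le2\|\psi(a,t)\|+3|t|\le14\|\psi(a,t)\|.$$
We can therefore continue with $\varphi_{m+1}=\Phi_{k-m}\circ\psi$.

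By Lemma \ref{l:BU}, the construction stops at some $m\le N$. At that
stage every $w\in r^{-1}X_r$ is within $1/4$ of some $\varphi_m(a)$, and
necessarily $\|a\|_1\le5/2$. The ball of radius $5/2$ in $\ell_1^m$ has a
$1/L_{m+1}$-net whose cardinality is bounded by a number $M$ depending
only on $N$. The balls of radius $1/4+1/12=1/3$ centred at the images of
its points cover $r^{-1}X_r$.\ep

\noindent\textbf{End of the proof of Theorem \ref{i:small}.} Let $k>N$,
and let $r$ be given by Lemma \ref{l:cover}. By \eqref{e:b},
$b(S^r)\subset X_r$. If $b(g)$ and $b(h)$ lie in the same ball of radius
$r/3$, then $\|b(g^{-1}h)\|\le2r/3$, and \eqref{e:b} gives
$|g^{-1}h|\le3r/4$. So $S^r\subset FS^{3r/4}$ for some set $F$ with at
most $M$ elements. Multiplying on the right by powers of $S$, we get
$$\mu(S^{n+r/4})\le M\mu(S^n)\qquad\text{for all }n\ge3r/4.$$
Going from $r_k$ to $r_{k+1}$ takes at most $44\cdot12^N$ steps of length
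$r/4$. Hence
$$\mu(S^{r_{k+1}})\le M^{44\cdot12^N}\mu(S^{r_k})\qquad
\text{for all }k>N.$$
Thus $G$ has polynomial growth, and is Euclidean by Proposition
\ref{p:poly}.\ep

\appendix
\section{Groups with polynomial growth}\label{app}

The following statement is a combination of published results.

\begin{Prop}\label{p:poly}
If $G$ has polynomial growth and embeds quasi-isometrically into a
superreflexive Banach space, then $G$ is Euclidean.
\end{Prop}

\bpr By theorems of Losert \cite{Lo2,Lo3}, $G$ has a maximal compact
normal subgroup, and the quotient embeds as a closed cocompact subgroup of
a semidirect product $N\rtimes L$, where $N$ is a simply connected
nilpotent Lie group and $L$ is compact. Give $N$ a left-invariant
Riemannian metric which is also $L$-invariant. Then $G$ acts properly,
cocompactly and isometrically on $N$, and in particular is quasi-isometric
to $N$.

A non-abelian simply connected nilpotent Lie group has no quasi-isometric
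embedding into a uniformly convex Banach space. This is due to Pauls
\cite{Pa} for Hilbert spaces, and follows in general from \cite{CK,LN};
see \cite[\S1]{Ry}. So $N$ is abelian, and is therefore a Euclidean
space.\ep

\end{document}
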